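# Proof of supersolid order for bosons with two-body and three-body interactions on a triangular lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hard-core bosons with nearest neighbor and three-body repulsions on the triangular lattice have a supersolid ground state. For strong nearest neighbor repulsion and a small, fixed density of vacancies in the 2/3 solid, crystalline order and Bose–Einstein condensation coexist in the thermodynamic limit. The result covers an open set of finite couplings, as well as the cases of zero and infinite three-body repulsion. In the last case we locate the solid–supersolid transition exactly and show that the density is continuous there.

## I. Introduction

A crystal becomes a supersolid if its vacancies condense without destroying the crystalline order [1]. The standard lattice example is the hard-core Bose gas on the triangular lattice. The evidence comes from semi-classical theory [2], quantum Monte Carlo simulations [3,4], and an effective model of defects on a honeycomb backbone [5]. The outcome is not automatic: on the square lattice, domain walls can preempt the supersolid [6].

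Polar molecules allow strong three-body interactions [7]. Zhang, Wen and Yu [8] added them to the triangular model and computed its phase diagram by approximate and numerical methods. They argued that the 2/3 supersolid survives even infinite three-body repulsion.

To our knowledge, supersolid order has not been proved for any value of these couplings. The classical proofs of lattice condensation use reflection positivity at half filling [9]. A recent preprint [10] proves condensation without that tool, but for a dilute three-dimensional gas with no crystalline background.

The Hamiltonian of Ref. [8] is

$$H=-t\sum_{\langle ij\rangle}(b_i^\dagger b_j+b_j^\dagger b_i)+V_2\sum_{\langle ij\rangle}n_in_j+V_3\sum_{\langle ijk\rangle}n_in_jn_k-\mu\sum_i n_i ,\tag{1}$$

where $t>0$ and $\langle ijk\rangle$ runs over elementary triangles. The bosons move in an $L\times L$ rhombus $\Lambda$. The sites outside are frozen in one of the three *solids*, in which one sublattice is empty and the remaining honeycomb is full. The value $V_3=\infty$ forbids full triangles.

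Let $\rho$ be the density and $S(\mathbf Q)=L^{-4}\langle|\sum_j n_je^{i\mathbf Q\cdot\mathbf r_j}|^2\rangle$, with $\mathbf Q=(4\pi/3,0)$. Put
$$\nu=(3V_2+3t-\mu)/t .$$

**Theorem.** *There are absolute constants $C_0,\nu_0,c,C>0$ with the following property. Suppose*
$$V_2\ge C_0t,\qquad 0\le V_3\le\infty,\qquad 0<\nu\le\nu_0,\qquad V_2+V_3\ge t/\nu^{2}.$$
*Then for $L\ge L_0(\nu)$ the zero-temperature Gibbs state satisfies*

1. *$c\nu\ln(1/\nu)\le 2/3-\rho\le C\nu\ln(1/\nu)$;*
2. *$S(\mathbf Q)\ge1/10$, and $S(\mathbf Q)\to1/9$ uniformly as $\nu\to0$;*
3. *$L^{-4}\sum_{i,j}\langle b_i^\dagger b_j\rangle\ge c\nu^2$.*

*If $V_2\ge C_0t$, $V_3=\infty$ and $\nu<0$, the perfect solid is the unique ground state.*

Section II proves local energy inequalities, and Sec. III turns them into estimates on world lines. Section IV proves condensation by a strategy taken from Ref. [10]: freeze most world lines, change the rest along a random route that avoids bad cells, and bound a second moment. That strategy rests on unpredictable paths [11,12]. The new elements here are the control of the frustrated quantum crystal and the use of closed routes in space and imaginary time, which makes two space dimensions sufficient.

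We set $t=1$, $\ell=\ln(1/\nu)$ and $\xi=\lceil\nu^{-1/2}\rceil$. Constants never depend on $\nu,L,V_2,V_3$, and $o(1)$ refers to $\nu\to0$. The ground energy over all particle numbers is $E_0$. We write $A\preceq B$ for an inequality of quadratic forms on nonnegative wave functions. By the Perron–Frobenius theorem, it suffices to treat nonnegative ground states. A box is a lattice rhombus, and $3B$ is the box concentric with $B$ and three times as wide.

## II. Defects in the 2/3 solid

### A. Local energy

A triangle containing $k\ne2$ bosons is a *defect*. A *link* is a bond between two holes. Let $N_l,m_0,m_3$ count links, empty triangles and full triangles. The number of missing bosons is $N_h=\frac16\sum_\triangle(2-k)$. Counting by triangles gives
$$N_l=3N_h+\tfrac12(m_0+m_3),\qquad \sum n_in_j=-3N_h+\tfrac12(m_0+m_3)+\text{const}.$$
Hence, up to a constant,
$$H=-\mathcal T+N_l+Um_0+U'm_3-\nu N_h,\tag{2}$$
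where $\mathcal T$ is the hopping operator, $U=(V_2-1)/2$ and $U'=U+V_3$.

Call a hop *ordinary* if the occupations alternate on the ring of eight sites around its bond. Equivalently, no triangle touching the bond is empty or full before or after the hop. The hole in an ordinary hop is of one of two types.

- A Y has three links at $120^\circ$. Charge $\frac12$ to each of the two links next to the hopping bond.
- A V has exactly two links, at $120^\circ$, and at most one ordinary hop. Charge $\frac12$ to both links.

Consider a link from a Y to a hole $z$. The Y can charge it from a given side only if $z$ has no link at $120^\circ$ on that side. Thus a YY link carries no charge, and no link carries more than 1. Call a link *saturated* if it carries 1, and let $\mathcal D\ge0$ be the total shortfall over all links. Then
$$H=\mathcal E-\mathcal T'-\nu N_h,$$
$$\langle\psi,\mathcal E\psi\rangle=\sum_{\text{ordinary }\{\omega,\omega'\}}(\psi_\omega-\psi_{\omega'})^2+\sum_\omega(\mathcal D+Um_0+U'm_3)\psi_\omega^2,\tag{3}$$
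where $\mathcal T'$ contains the other hops.

Attach each term to one of its sites, so that $\mathcal E=\sum_x\mathcal E_x$. Write $\mathcal E(Z)$ for the sum over $Z$, and $\tilde{\mathcal E}_x$ for the sum over a large fixed ball about $x$. Call $x$ *crowded* unless the ball of radius 20 about $x$ shows a solid with at most one vacancy.

**Lemma 1.** $\mathbf 1\{x\text{ crowded}\}\preceq C\tilde{\mathcal E}_x$.

*Proof.* Consider a configuration of the infinite lattice from which ordinary hops never lead to an unsaturated link, an empty triangle or a full triangle. We show that it is a solid with at most one vacancy. Saturation implies three rules:

- No two Y's are linked.
- A V is linked only to V's and Y's, and its hop is ordinary.
- A hole with one link is linked to a Y, and both hops of that Y next to the link are ordinary.

Suppose there is a V. In coordinates along two unit vectors at $60^\circ$, let it hop from $(0,0)$ to $(1,0)$. Then $e=(0,1)$ and $(2,0)$ are occupied, while $p=(-1,1)$, $p'=(1,1)$ and $(2,-1)$ are holes. Put
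$$u=(-1,2),\quad u'=(0,2),\quad w=(-2,1),\quad w'=(2,1).$$

Assume that $w$ is occupied. Since $p$ is linked to a V, $u$ is a hole. After the hop $p$ has one link, so $u$ is a Y, and $u'$ is a hole but not a Y. Before the hop $p'$ therefore needs a second link, so $w'$ is a hole. After the hop, the link from $p'$ to $(1,0)$ is saturated only if the hop $e\to p'$ is ordinary. But its ring contains the adjacent holes $u,u'$. So $w$ is a hole. By reflection, so are $w'$ and $(3,-1)$.

The triangle $e,u,u'$ is not full, so by reflection we may take $u$ to be a hole. Before the hop $p$ is then a Y, and saturation of its link to $(0,0)$ forces $u'$ to be occupied. Thus $p'$ is linked only to $w'$, and the hop $(2,0)\to w'$ must be ordinary. But its ring contains the adjacent holes $(2,-1),(3,-1)$. Hence no V ever occurs.

A hole with two opposite links would become a V when a neighboring Y hops. So the links form disjoint stars, and filling their centers gives a solid. Two vacancies could be moved together until they share a neighboring hole, which would have two links. This proves the claim.

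By compactness, a bounded number of nearby ordinary hops leads from any crowded pattern to one with a diagonal term of at least $\frac12$ in (3). If the boundary blocks one of these hops, its missing charge already supplies such a term. The Cauchy–Schwarz inequality along the sequence proves the lemma. ∎

An occupied site of $\Lambda$ is *admissible* if the configuration agrees with a solid within distance 5 of it. Emptying it creates an *isolated vacancy*. Creating or filling an isolated vacancy does not affect whether any other vacancy is isolated.

A hop is *free* if it moves a vacancy that is isolated before and after. A *core site* is a vertex of a defect that contains no isolated vacancy. Let $N(Z)$ and $X(Z)$ count the isolated vacancies and core sites in $Z$. Let $q_x$ indicate that $x$ is a vertex of any defect. Core sites are crowded, so Lemma 1 controls $X$.

Let $\mathcal T^{\rm nf}$ contain all hops that are not free. For any $\eta>0$ and $V_2\ge C_0(\eta)$,
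$$\mathcal T'_x\preceq\eta\tilde{\mathcal E}_x+\frac{C_\eta}{U'},\qquad \mathcal T_x^{\rm nf}\preceq C\tilde{\mathcal E}_x+\frac{C}{U'}.\tag{4}$$
Indeed, if $\omega'$ has a full triangle at the bond, use $2\psi_\omega\psi_{\omega'}\le c\eta U'\psi_{\omega'}^2+\psi_\omega^2/(c\eta U')$. In every other non-free hop, both configurations are crowded. If $\omega'$ has an empty triangle at the bond, use $2\psi_\omega\psi_{\omega'}\le U^{1/2}\psi_{\omega'}^2+U^{-1/2}\psi_\omega^2$ and Lemma 1. For ordinary non-free hops, use Lemma 1 directly.

If $V_3=\infty$, then (3) and (4) give $H\succeq-\nu N_h$. Here $N_h\ge0$, with equality only for the perfect solid. This proves the last statement of the theorem. From now on $\nu>0$ and $1/U'\le3\nu^2$.

We also need a bound for a large box $B$ of side $r$:
$$N(B)\preceq1+Cr^2\ln r\;\mathcal E(3B).\tag{5}$$
To prove it, fix everything except one isolated vacancy. Regard $\psi$ as a function $f$ of its position on a honeycomb, extended by zero to inadmissible sites. If $B$ contains another isolated vacancy, $f$ vanishes next to it. Effective resistances in $3B$ are $O(\ln r)$, so $\sum_Bf^2$ is at most $Cr^2\ln r$ times the Dirichlet form of $f$. That form consists of free hops and of boundary terms, which are controlled by Lemma 1 or by $\mathcal D$. Summing over the fixed data gives (5).

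### B. Removing defects

**Proposition 2.** *For every finite union $Z$ of disjoint boxes of side $\xi$,*
$$H-E_0\succeq c\,\mathcal E(Z)-C\nu^2\ell|Z|.\tag{6}$$

*Proof.* Given $\psi\ge0$, sample $\omega$ from $\psi^2$ and modify it at random. The square root of the resulting law is a trial state. By Cauchy–Schwarz, its amplitude for a hop is at least the sum of the geometric means of the probabilities over any one-to-one pairing of preimages.

*The region.* Start with one *seed* in each box of $Z$, and process the seeds in a fixed order. Give each seed $s$ a disc whose radius $r_s$ is independent and exponential with mean $K_1\xi$. Every core site within $3\xi$ of this disc becomes a seed. When the process stops, put $d(x)=\min_s(|x-s|-r_s)$. No core site has $0<d\le3\xi$.

Call $x$ *near* if $d(x)\le4\xi$. Call it *deep* if the first disc that comes within $4\xi$ of $x$ contains $x$. Neither event depends on $\omega$ within $\xi/2$ of $x$. Let $\vartheta_x(\omega)$ be the probability that $x$ is near. By lack of memory, $x$ is deep with probability at least $e^{-4/K_1}\vartheta_x$. For large $K_1$, this gives $\vartheta_y\ge\vartheta_x/2$ when $|x-y|\le\xi$. Summing the expected areas of the discs gives
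$$\sum_x\vartheta_x\le CK_1^2\Big(|Z|+\xi^2\sum_{x\text{ core}}\vartheta_x\Big).\tag{7}$$

*The modification.* Fill each isolated vacancy $x$ independently with probability $\sin^2\theta_x$. Here $\theta=\pi/2$ for $d\le\xi$, $\theta=0$ for $d\ge2\xi$, and $\theta$ is linear in $d$ in between.

Almost surely, the boundary of $\Omega=\{d\le\xi/2\}\subset\mathbb R^2$ consists of disjoint Jordan curves. Each now lies in a band of perfect solid. The components of $\Omega$ and of its complement form a tree under adjacency. Work inward from the unbounded component. Replace each component of $\Omega$ by the solid matching its outer boundary. Translate the contents of each enclosed component by at most one lattice step so that they match this solid.

Components that approach each other lie in the same band, so they receive consistent choices. Components meeting the frozen exterior keep its solid. The result obeys the boundary condition. All defects in $\Omega$, including domain walls, have been deleted, and no defect has been created.

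*The energy.* Fix the radii. Pair preimages that have the same seeds, the same configuration on $\Omega$ and the same filled vacancies. At sites that are not near, the energy is unchanged. At deep sites it decreases by at least $\mathcal E_x-\mathcal T'_x$, apart from the $\nu N_h$ term.

At the remaining sites we may lose the non-free hops. A free hop $x\to y$ keeps the fraction $\cos\theta_x\cos\theta_y$ of its amplitude. Together with its charge on the links, it contributes to the decrease
$$\sin^2\!\theta_x\,\psi_\omega^2+\sin^2\!\theta_y\,\psi_{\omega'}^2-2(1-\cos\theta_x\cos\theta_y)\psi_\omega\psi_{\omega'}\ge-(\theta_x-\theta_y)^2\psi_\omega\psi_{\omega'}.$$
Since $(\theta_x-\theta_y)^2\le C\nu$, averaging over the radii gives
$$H-E_0\succeq\sum_x\vartheta_x\Big[e^{-4/K_1}\mathcal E_x-\mathcal T'_x-\tfrac4{K_1}\mathcal T_x^{\rm nf}-C\nu q_x\Big].$$

The weight $\vartheta_x$ commutes with all operators near $x$, so (4), (5) and Lemma 1 hold with these weights. Fix $\eta$ small and $K_1$ large, and apply (5) with $r^2$ a small multiple of $\xi^2/\ell$. The right side is then at least $c\sum\vartheta_x\mathcal E_x-C\nu^2\ell\sum\vartheta_x$. Insert (7). Its core term acquires the coefficient $C\nu\ell=o(1)$ and is absorbed by Lemma 1. Finally, $\vartheta=1$ on $Z$. ∎

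### C. Adding vacancies

**Proposition 3.** *There are absolute constants $K_0,c_1$ such that, for every union $Z\subset\Lambda$ of disjoint boxes of side $w=K_0\xi$,*
$$H-E_0\succeq\frac{c\nu}{\ell}\big(c_1\nu\ell|Z|-N(Z)\big).\tag{8}$$

*Proof.* We use a nearest neighbor cutoff of Dyson's type [13]. In each box $B$, independently, empty at most one site, choosing $x$ with probability $f_\omega(x)^2$, where
$$f_\omega(x)=(2w)^{-1}\chi(x)\,n_x\,g\big(\operatorname{dist}(x,\text{defects})\big).$$
Here $0\le\chi\le1$ is a bump in the middle of $B$ with $|\nabla\chi|\le C/w$. The function $g$ rises logarithmically from 0 at distance 10 to 1 at distance $\sqrt\xi$.

Let $q$ count the defect vertices that can affect $f$. Then $c-Cq/\xi\le\|f\|^2\le\frac14$. The new vacancy contributes its honeycomb Dirichlet form minus $\nu\|f\|^2$, and this form is at most $Cw^{-2}(1+q/\ell)$.

An old hop loses at most the fraction $\|f_\omega-f_{\omega'}\|^2$ of its amplitude. This is $O(w^{-2}/\ell)$ for a free hop and $O(1/\xi)$ otherwise. For large $K_0$, using (4), we obtain
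$$H-E_0\succeq\sum_B\big[c\nu-C\nu N(B)/\ell-C\mathcal E(B)/\xi\big].$$
Add a multiple $O(1/\xi)$ of (6) to cancel the last term. The error per box is $O(\nu\ell/\xi)=o(\nu)$. ∎

In a ground state, (6) gives $\langle X\rangle\le C\langle\mathcal E\rangle\le C\nu^2\ell L^2$. Equation (8), and (5) with $r^2\approx\xi^2/\ell$, place $\langle N\rangle/L^2$ between two multiples of $\nu\ell$. Since $|N_h-N|\le CX$, statement 1 follows.

## III. World lines

### A. Two estimates

Fix a ground state $\psi\ge0$ and a long time interval $[-\Theta,\Theta]$. Expanding $\langle\psi,e^{-2\Theta(H-E_0)}\psi\rangle=1$ in hops defines a probability measure on histories $\omega_s$. Each $\omega_s$ has law $\psi^2$.

Let $F_s$ be diagonal, let $a_s$ be a function of a hop, and let $\mathcal T[a_s]$ be the hopping operator with amplitudes $e^{a_s}-1$. If $F_s+\mathcal T[a_s]\preceq H-E_0+g_s$ for numbers $g_s$, then
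$$\mathbb E\exp\Big(\int F_s\,ds+\sum_{\rm hops}a_s\Big)\le\exp\int g_s\,ds.\tag{9}$$
This follows by differentiating the norm of the positively evolved vector.

A *track* is a portion of the world line of an isolated vacancy that moves by free hops. Let $P$ be the law of the honeycomb walk with rate 1 per bond. Adding an admissible path $\zeta$ of duration $|\zeta|$ multiplies the weight of a history by exactly
$$e^{\nu|\zeta|}P(d\zeta).\tag{10}$$

Take separated space-time boxes $W_v\times[s,s']$, where $s,s'$ may depend on $v$ and $\nu(s'-s)\le C$. Let $Y_v$ count the tracks on $[s,s']$ in $W_v$ that have some local property. Suppose that, whatever the rest of the history, such paths from $a$ to $b$ have $P$-measure at most $\mathcal K_v(a,b)$. Then
$$\mathbb E\prod_vY_v\,\mathbf 1\{N(W_v)\le n_*\text{ at }s\text{ and }s'\}\le\prod_vCn_*\|\mathcal K_v\|.\tag{11}$$
To see this, erase the tracks using (10). Filling a vacancy at time $s$ and recording its position is an operator of norm at most $\sqrt{n_*}$. So is the reverse operation at $s'$. In between, the record evolves by $\mathcal K_v$ and the system by the contraction $e^{-u(H-E_0)}$.

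We may also sum over $s,s'$ among the hop times near $W_v$. This inserts two local hopping operators and two time integrals, which cost a factor $\xi^{C}$ when $W_v$ has side $O(\xi)$.

### B. Typical cells

Put $R=K\xi$, $T=\alpha\xi^2$ and $n=K^2\ell$. Tile the lattice by cells of side $R$. A *node* $v=(u,j)\in\mathbb Z^2\times\mathbb Z$ has the cell $\square_v$ with index $u$, the level $j$, and the times
$$s_v^\pm=(3j\pm2)T,\qquad I_v=[s_v^-,s_v^-+10T].$$
Let $\square_v^m$ be the cell enlarged by $m$ layers of cells, and let $W_v=\square_v^5$. Distances between nodes are taken in the maximum norm. *Grid times* are the multiples of $\tau=T/\lceil\ell^4\rceil$.

The *capacity* of a moving set is the $P$-measure of the walks that come within distance 5 of it, summed over starting points. Capacity is subadditive. For a path of duration $u$ with $m$ jumps it is at most $C(1+u+m)$. A path is *smooth* if, on every grid interval, its diameter is at most $\xi/\ell$ and its capacity is at most $C_1\tau/\ell$.

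For large $C_1$, a free walk of duration at most $10T$ is smooth except with probability $e^{-c\ell^2}$. The diameter bound is the Gaussian tail. For the capacity, consider the time that two walks spend within distance 5 during $[0,2u]$. Its total measure is $O(u)$, and after a meeting before time $u$ its mean is at least $c\ln u$. So the mean capacity for duration $u$ is at most $Cu/\ln u$. Now divide a grid interval into $\lceil\sqrt\tau\rceil$ parts, truncate their jump counts at $C\sqrt\tau$, and apply Azuma's inequality.

A track in $\square_v^1$ is *loose* if the admissible paths in $\square_v^1$ that could replace it, with the same endpoints, have $P$-measure at least $p\nu$.

Events indexed by nodes are *$\delta$-rare* if any $m$ of them occur together with probability at most $\delta^m$. At the cost of replacing $\delta$ by $C\delta^{1/C}$, it suffices to test well separated nodes, and we may unite a bounded number of families.

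**Lemma 4.** *There is an absolute $\alpha>0$, and for every $\delta>0$ there are $K,p$, such that for each fixed $\kappa\le1$ and small $\nu$ the failure of the following properties is $\delta$-rare. The constants $c,C$ in them are absolute.*

- *(G1) During $I_v$, the number of non-free hops affecting $W_v$, the integral of $X(W_v)$ and its maximum are all at most $C\alpha n$.*
- *(G2) At grid times in $I_v$, $N(W_v)\le Cn$, and $N(b)\le C\kappa\ell$ for every box $b\subset W_v$ of side $\kappa\xi$.*
- *(G3) All tracks in $W_v\times I_v$ are smooth.*
- *(G4) If $W_v\subset\Lambda$, at least $cn$ tracks start in $\square_v$, last through $I_v$ inside $\square_v^1$, and have loose initial parts of durations $T,4T,7T,10T$.*

*The failure of (G1)–(G3) is $o(1)$-rare.*

*Proof.* For (G1), apply (9) with $F=\lambda X$ and with $a=\lambda$ on non-free hops. For small $\lambda$, Lemma 1, (4) and (6) give $\int g\le C\alpha n$ per node. The maximum is then controlled because only non-free hops change $X$, each by a bounded amount.

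Next we compare fixed times with time averages. Let $N_\phi$ count isolated vacancies with a fixed Lipschitz weight $\phi(x/\xi)$. Its value at any time in $I_v$, minus its average over $I_v$, equals $\sum_{\rm hops}h(s)\Delta N_\phi$ with $|h|\le1$. Take $a_s=\pm\lambda h\Delta N_\phi$. This is odd under reversal of the hop, so only $\cosh a-1$ enters the quadratic form. By (4)–(6), the form is at most $C\lambda^2(H-E_0)$ plus $C\lambda^2\nu\ell$ per node.

Thus, for any fixed $\epsilon>0$, a deviation $\epsilon\ell$ is $e^{-c\ell}$-rare. The time may depend on the node, so we can sum over all $O(\ell^4)$ grid times.

Equation (5) with $r^2\approx\kappa\xi^2/\ell$, together with (6), gives for separated boxes
$$H-E_0\succeq\frac{c\nu}\kappa\sum_b\big(N(b)-C\kappa\ell\big).$$
By (9) this bounds the time averages, and (G2) follows. The bound on $N(W_v)$ is the case $\kappa=1$. In the same way, (8) gives $N(\square_v)\ge c_2n$ at time $s_v^-$, with $c_2$ absolute. The failure of the corresponding time-average bound is $e^{-c\alpha K^2}$-rare.

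For (G3), a maximal track in $W_v$ within one grid interval begins and ends at grid times or hop times. Apply (11) with $n_*=|W_v|$. A translation invariant kernel has norm at most a constant times its total mass, so the bound per node is $\xi^Ce^{-c\ell^2}$.

For (G4), assume (G1)–(G3) and discard three classes of the vacancies present in $\square_v$ at time $s_v^-$.

- Those that cease to be isolated inside $\square_v^1$ number at most $C\alpha n$. Fix $\alpha$ so that this is less than $c_2n/4$.
- Those that leave $\square_v^1$ are displaced by $R/2$ at some first grid time. The corresponding kernels have total norm at most $CT/R^2\le C/K^2$.
- For those that are not loose, the kernel is at most $p\nu$ on $\square_v^1\times\square_v^1$. Its norm is at most $CpK^2$.

Apply (11) with $n_*=Cn$, and then Markov's inequality. Choose $K$ large and then $p$ small. Except on a rare event, each of the last two classes has fewer than $c_2n/4$ members. ∎

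### C. Solid order

Two non-defect triangles sharing an edge belong to the same solid. So if $n_x$ differs from the boundary solid, either $x$ is an isolated vacancy, or a connected set of core sites contains or surrounds $x$. The first case has average probability $O(\nu\ell)$. Core sets of diameter at most $R$ contribute $CR^2\nu^2\ell=o(1)$.

A larger core set meets a connected family of $m\ge1$ cells, within $Cm$ cells of $x$. Each has $X(W_v)\ge cR$, so (G1) fails there. Summing over such families gives probability $o(1)$. Hence the expected fraction of sites that differ from the boundary solid is $o(1)$. This proves statement 2.

### D. Room for new world lines

Assume (G1) and fill the isolated vacancies. By the isoperimetric inequality, all but $O(n^2)$ sites of $W_v$ then belong to one solid. This *ambient* solid is constant during $I_v$, since each hop changes boundedly many sites.

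**Lemma 5.** *For every $p'>0$ there are $\kappa,c'>0$ such that (G1)–(G3) imply the following. Let $F,F'\subset\square_v^3$ be sets of at least $p'\xi^2$ ambient honeycomb sites. On any subinterval of $I_v$ whose length is a positive multiple of $T/3$, the admissible paths in $\square_v^4$ from $F$ to $F'$ have total measure at least $c'\xi^2$.*

*Proof.* Use boxes of side $\kappa\xi$ and time steps $\kappa^2T/3$, with $1/\kappa$ an integer. Between equal or adjacent boxes $b,b'$, the free kernel confined to $5b$ is at least $c/(\kappa\xi)^2$.

We bound the total measure lost in one step. Tracks present at grid times remove at most
$$C(\kappa^2T/\tau)\cdot\kappa\ell\cdot\tau/\ell\le C\kappa^3\xi^2 .$$
Newly born tracks, core sites and non-ambient starting points remove $O(n\tau/\ell+n^2)=o(\xi^2)$. So the admissible kernel keeps half the free lower bound on all but a fraction $C\kappa$ of the pairs in $b\times b'$.

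A lower bound on a subset of $b$ of relative size $p_0$ therefore passes, with a constant loss, to all but a fraction $C\kappa/p_0$ of $b'$. Each of $F,F'$ has relative size at least $p_0=cp'/K^2$ in some box. Choose $\kappa\ll\min(p_0^2,1/K)$ and iterate along a chain of boxes joining the two. The number of steps is independent of $\nu$. ∎

## IV. Off-diagonal order

### A. Movable pieces

The *successors* of a node $v$ are the 27 nodes within distance 1, including $v$, and the node $v+(0,0,2)$. For each node inside the space-time volume, mark each isolated vacancy in $\square_v$ at time $s_v^-$ independently with probability $M/\ell$. Label the mark by a uniformly chosen successor $v'$.

A mark defines a *piece* of type $(v,v')$ if its track lasts until $s_{v'}^+$, stays in $\square_v^4$, and carries no other mark. Its first point is a *source* of $v$, and its last point is a *sink* of $v'$.

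Erase all pieces. The *bath* consists of the remaining history, the remaining marks, and the lists of sources and sinks of every node. It does not record which source is joined to which sink. A remaining mark fails to define a piece for a reason visible in the bath, because its track cannot enter a piece without meeting another mark.

By (10), the conditional law of the set $\pi$ of pieces, given the bath, is therefore proportional to
$$\prod_{\zeta\in\pi}k(d\zeta)\;\mathbf 1\{\text{the pieces avoid each other}\}.\tag{12}$$
Here $\pi$ matches sources to sinks, and to avoid means to stay farther apart than 5. The measure $k$ is $P$ restricted to confined paths that are admissible for the bath, times a factor in $[\frac12,C]$. This factor is $e^{\nu|\zeta|}$ times the probability of receiving no further mark. Let $k_{ab}\le C\nu$ be the total mass from $a$ to $b$.

A source or sink of $v$ is *open* if bath-admissible paths in $\square_v^2$ of duration $T/3$ lead from it to at least $p'\xi^2$ sites, each with $P$-measure at least $p'\nu$. For sinks, time runs backward. With $p'=cp/K^2$, both ends of a loose piece are open, because the free kernel at times of order $T$ is at most $C\nu$. We fix $\kappa$ by Lemma 5.

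A path is *thin* if it is smooth and lies at least $4\xi/\ell$ from every source and sink other than its own, at the time of that source or sink. Let $J_{vv'}$ count the pieces of type $(v,v')$ with open ends. A node $v$ is *good* if

- (a) the nodes within distance 11 have at most $M^2$ sources and sinks in total;
- (b) $k_{ab}\ge c_*\nu$ for all open sources $a$ of $v$ and open sinks $b$ of its successors;
- (c) all pieces from nodes within distance 10 are thin;
- (d) $J_{vv'}\ge\sqrt M$ for all successors $v'$.

Other nodes are *bad*. Pieces from nodes farther apart than 10 cannot meet.

**Lemma 6.** *For every $\delta>0$ the constants can be chosen so that bad nodes are $\delta$-rare away from the boundary, even with $\sqrt M+1$ in (d). The constant $c_*$ does not depend on $M$, which may be arbitrarily large.*

*Proof.* Condition on the history. By Lemma 4 we may assume (G1)–(G4) near $v$. Open ends lie on the ambient honeycomb, since they reach of order $\xi^2$ sites. Erasing pieces only enlarges the set of admissible paths. So Lemma 5 gives (b).

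The marks are independent. The count in (a) has mean at most $CK^2M$. The tracks in (G4) supply pieces of each type with mean at least $cK^2M$. Thus (a) and (d) fail with small probability for large $M$.

For (c), use (G3), and use (G2) with a second constant $\kappa'$. At the relevant times, at most $Cn\kappa'\ell$ pairs of vacancies are within $4\xi/\ell$ of each other. The probability that both members of some such pair are marked is at most $CK^2M^2\kappa'$. Choose $\kappa'$ small.

These events are conditionally independent at well separated nodes. ∎

Let $v$ be good, and let $a,b$ be as in (b). Then
$$k(\text{paths }a\to b\text{ that are not thin})=o(\nu),\qquad k(\text{paths }a\to b\text{ that meet }\zeta)=o(\nu),\tag{13}$$
uniformly over thin paths $\zeta$ that have neither $a$ nor $b$ as an end.

The first bound follows from the estimate for smooth paths. In addition, each of at most $M^2$ intermediate points excludes a mass $O(\nu/\ell^2)$, and $a,b$ are already separated from the other ends by (c).

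For the second bound, $\zeta$ is far from $a$ during the first grid interval. In the $m$-th later interval the walk starts with density at most $C/(m\tau)$, so it meets $\zeta$ with probability at most $C/(m\ell)$. The sum over the first half of the path is $O(\ln\ell/\ell)$, and the other half contributes a factor $C\nu$. Time reversal treats the second half.

### B. Closed routes

Let $h_0=\lfloor L/(100R)\rfloor$. Take a cell $u$ within distance $h_0$ of the center, and let $u'=u+(h,h')$ with $h_0\le h\le2h_0$ and $|h'|\le h/2$.

We use the unpredictable walk of Häggström and Mossel [11],
$$S_i=\sum_{0\le r<i}\ \sum_{m\ge1}\upsilon_{m,\lfloor r/2^m\rfloor},$$
where the $\upsilon_{m,\cdot}$ are independent and uniform on $[-1/(4m^2),1/(4m^2)]$. Its steps are smaller than $0.42$. Given the variables used up to time $i$, the sum $S_{i+r}$ for $r\ge4$ contains a fresh term $2^m\upsilon_{m,\cdot}$ with $r/4\le2^m\le r$. Its conditional density is therefore at most $C(\ln r)^2/r$.

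With an independent copy $S'$ and $\bar\imath=\min(i,h-i)$, join the nodes
$$\big(u_1+i,\ u_2+\lfloor ih'/h+S_{\bar\imath}\rfloor,\ 1+\lfloor\bar\imath/2+S'_{\bar\imath}\rfloor\big),\qquad0\le i\le h,$$
by shortest nearest neighbor paths. This is the upper arc. The lower arc is its mirror image in level 0. The closed route $\gamma$ follows the lower arc, jumps from $(u',-1)$ to $(u',1)$, returns along the upper arc, and closes through $(u,0)$.

For two independent routes put $Y=\sum_{v\in\gamma}e^{-\operatorname{dist}(v,\gamma')}$. There is an absolute $\epsilon_0>0$ with
$$\mathbb E\,e^{\epsilon_0Y}\le2 .\tag{14}$$
By symmetry it suffices to consider the first half of one arc. There the conditional mean of the remaining sum is bounded, because $\sum_r(\ln r)^4/r^2<\infty$. Expanding powers gives $\mathbb EY^m\le C^mm!$, and (14) follows.

Group the bad nodes into clusters connected by steps of length 1 in the maximum norm. Abandon $\gamma$ if a cluster meeting it at level $j$ has at least $|j|-1$ nodes. The level grows linearly away from the ends of the arcs. So by Lemma 6, abandonment has probability at most $\frac12$ for small $\delta$.

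Otherwise we use Kesten's boundary theorem [14]. For a finite cluster of this kind, the adjacent sites that can be joined to infinity by a nearest neighbor path outside it form a connected set. These sites are good. Detour each arc through them and erase loops, by a fixed rule. This gives a cycle
$$\Gamma(\gamma,\pi)=(v_1,\dots,v_m)$$
of distinct good nodes, each a successor of the previous one. Its arcs remain on opposite sides of level 0.

Now modify $\pi$. At each $v_i$, choose uniformly a piece $\sigma_i$ of type $(v_i,v_i)$ with open ends. For $i=1,\dots,m$ in turn, sample a path $\beta_i$ from $k$, joining the source of $\sigma_i$ to the sink of $\sigma_{i+1}$, with indices taken cyclically. Condition it to be thin and to avoid $\beta_1,\dots,\beta_{i-1}$ and all of $\pi$ except $\sigma_i,\sigma_{i+1}$. By (13), its normalizer satisfies
$$z_i=(1-o(1))k_{ab}.\tag{15}$$
The result is $\hat\pi=\pi-\sigma+\beta$.

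Exactly one removed piece is present at time 0, namely the one at $(u,0)$. Exactly one added piece is present then, namely the one from $(u',-1)$ to $(u',1)$. So at time 0 the operation moves a single vacancy from $\square_u^4$ to $\square_{u'}^4$ and changes nothing else.

### C. The second moment

Let $\mathcal L$ be the density of the resulting sub-probability measure with respect to the law of marked histories. Then $\mathbb E\mathcal L\ge\frac12$. Exchanging the roles of $\sigma$ and $\beta$ in (12) gives $\mathcal L=\mathbb E_\gamma\sum_\Gamma\mathcal L_{\gamma\Gamma}$, where
$$\mathcal L_{\gamma\Gamma}(\hat\pi)=\mathbf 1\{\Gamma=\Gamma(\gamma,\pi)\}\sum_{\beta\subset\hat\pi}\int\prod_i\frac{k(d\sigma_i)}{(J_{v_iv_i}(\hat\pi)+1)\,z_i}.\tag{16}$$
Here $\beta_i$ runs over the pieces of type $(v_i,v_{i+1})$ with open ends. The thin path $\sigma_i$ joins the source of $\beta_i$ to the sink of $\beta_{i-1}$. It avoids the other $\sigma$'s and all of $\hat\pi$ except $\beta_{i-1},\beta_i$.

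The operation preserves (a)–(c) and changes the counts $J$ by amounts fixed by $\Gamma$. So the indicator in (16) depends only on $\hat\pi,\gamma,\Gamma$.

**Proposition 7.** *For small $\delta$, large $M$ and small $\nu$, we have $\mathbb E\mathcal L^2\le2$.*

*Proof.* Multiply (16) by a primed copy of itself. Call an index of either cycle *close* if its node is within distance 10 of the other cycle. Let $\mathcal N$ be the number of close indices, and put $\epsilon=C/\sqrt M+o(1)$.

*Step 1: removing conflicts.* A term is *clean* if $\beta$ and $\beta'$ have no piece in common and $\sigma$ avoids $\sigma'$. Fix $\hat\pi,\beta,\sigma$, and normalize the primed integrand to a probability measure.

Condition on everything except $(\beta'_j,\sigma'_j,\sigma'_{j+1})$. There are at least $\sqrt M$ choices for $\beta'_j$, and the other $\sigma'$ paths avoid all of them. By (b), (13) and (15), the weights of these choices have ratios bounded independently of $M$. At most one choice belongs to $\beta$. So $\beta_j'\in\beta$ has conditional probability at most $\epsilon$.

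Next condition on a family $\beta'$ disjoint from $\beta$, and on all $\sigma'$ paths except $\sigma'_j$. By (13), $\sigma_j'$ meets $\sigma$ with probability $o(1)$.

Both conflicts are impossible unless $j$ is close. Hence the clean terms carry at least the fraction $(1-\epsilon)^{2\mathcal N}$ of the total.

*Step 2: exact cancellation.* For a clean term,
$$\pi_0=\hat\pi-\beta-\beta'+\sigma+\sigma'$$
is a valid configuration. Change variables in (12). Now $\pi_0$ has the original law, $\sigma,\sigma'$ are summed over its pieces, and $\beta,\beta'$ are integrated against $k$.

At close indices, drop the constraints on the new path and use (15). Each such integral is at most $(1-\epsilon)^{-1}$. At any other index, $\pi$ and $\pi_0$ agree nearby, so $z_i$ is exactly the mass of the allowed $\beta_i$. Integrating in reverse order, these indices contribute 1.

The sum over $\sigma_i$ contributes $J_{v_iv_i}(\pi_0)/(J_{v_iv_i}(\hat\pi)+1)$. This equals 1 unless $v_i\in\Gamma'$, and is at most $1+\epsilon$ in that case. The same holds for primed indices. Therefore
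$$\mathbb E\mathcal L^2\le\mathbb E_{\gamma,\gamma',\pi_0}\sum_{(\Gamma,\Gamma')}e^{C\epsilon\mathcal N}.\tag{17}$$
The sum runs over consistent pairs: $\Gamma$ is the detour of $\gamma$ after the counts of $\pi_0$ are shifted along $\Gamma'$, and conversely.

*Step 3: counting the detours.* Let $\mathcal W$ be the set of nodes that are bad for $\pi_0$ with threshold $\sqrt M+1$. It contains the bad nodes of both $\pi$ and $\pi'$. Form its clusters using steps of length at most 20. Let $\mathcal U$ be the union of those that come within distance 20 of both routes.

A cluster of $\mathcal W$ that meets $\gamma$ and is not in $\mathcal U$ cannot meet $\Gamma'$. Its nodes have the same status in $\pi$ as in $\pi_0$. Thus $\Gamma$ is determined by the statuses on $\mathcal U$, and so is $\Gamma'$. There are at most $4^{|\mathcal U|}$ consistent pairs, and each has $\mathcal N\le C(Y+|\mathcal U|)$.

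A connected set near both $v\in\gamma$ and $\gamma'$ has at least $\max\{1,\operatorname{dist}(v,\gamma')/20-1\}$ nodes. Sum over families of disjoint connected sets $A$ near both routes. For small $\delta$, Lemma 6 gives
$$\mathbb E_{\pi_0}5^{|\mathcal U|}\le\exp\sum_A(5\delta)^{|A|}\le e^{\epsilon_0Y/2}.$$
For small $\epsilon$, the right side of (17) is then at most $\mathbb Ee^{\epsilon_0Y}\le2$. ∎

The constants have been chosen in the order $\epsilon_0,\delta,\alpha,K,p,\kappa,c_*,M,\kappa',\nu_0$.

Finally, discard the outcomes with $\mathcal L>8$, whose mass is at most $\frac14$. Let $m(\omega,\hat\omega)$ be the remaining joint measure of the time-0 configurations before and after the operation. Its mass is at least $\frac14$, and its marginals are bounded by $\psi^2$ and $8\psi^2$. Hence $m(\omega,\hat\omega)\le\sqrt8\,\psi_\omega\psi_{\hat\omega}$, and
$$\sum_{x\in\square_u^4}\ \sum_{y\in\square_{u'}^4}\langle b_x^\dagger b_y\rangle\ge\frac1{4\sqrt8}.$$
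There are at least $c(L/R)^4$ pairs $(u,u')$. Each pair of sites is counted a bounded number of times, and all other terms $\langle b_x^\dagger b_y\rangle$ are nonnegative. Since $R^{-4}\ge c\nu^2$, statement 3 follows. This completes the proof of the theorem.

## V. Conclusion

For strong nearest neighbor repulsion, the weakly doped 2/3 solid of the model (1) is a supersolid. At $V_3=\infty$ this proves the prediction of Ref. [8]. The transition then lies exactly at $\mu=3V_2+3t$, and the vacancy density grows continuously, on the scale $\nu\ln(1/\nu)$ of a dilute two-dimensional Bose gas [13]. At $V_3=0$ the theorem establishes part of the supersolid phase found in Refs. [2,3]. Particle–hole symmetry then gives the corresponding phase above filling 1/3.

The constants $C_0$ and $\nu_0$ are not evaluated, and the bound $c\nu^2$ on the condensate is presumably not sharp. The proof does not cover $V_2=0$, half filling or positive temperature. It establishes off-diagonal long-range order rather than a bound on the winding-number stiffness.
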